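\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\title{\bf Transitive factorisations in the symmetric group, and
ramified coverings in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\proof{\noindent{\bf Proof:\quad}}
\def\qed{\hfill$\Box$\medskip}
\def\symgp{{\mathfrak S}}
\def\cC{{\cal C}}
\def\cP{{\cal P}}
\def\bfk{{\bf k}}
\def\bfa{{\bf a}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}

\begin{document}
\maketitle

\begin{abstract}
We determine the number of simply ramified coverings of the projective line,
with generic branch points, over a field of odd characteristic $p$. The degree
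and the genus are arbitrary, and any tame ramification is allowed over two
further points. In degree less than $p$ this is the classical Hurwitz number.
We prove that, in every degree, it counts the transitive ordered factorisations
into transpositions in which each partial product has order prime to $p$.

In genus zero we also allow the factors to be $k$-cycles, for any $k<p$. The
generating series then satisfies the partial differential equation of Goulden
and Jackson for minimal transitive factorisations, with explicit new
coefficients that depend on the cycle lengths modulo $p$.

The method is to give the branch points distinct non-archimedean absolute
values. A minimum principle for the logarithmic derivative of the covering
then excludes all wild and inseparable degenerations.
\end{abstract}

\section{Introduction}
\subsection{Background}
Over the complex numbers, a ramified covering of the sphere is described by an
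ordered factorisation in the symmetric group, so coverings can be counted
combinatorially. Hurwitz~\cite{Hur} counted the coverings with simple branch
points in this way. Goulden and Jackson~\cite{GJ97} proved his genus zero
formula from a partial differential equation, which records how a
transposition joins and cuts cycles. In~\cite{GJ00} they extended the equation
to factors that are $k$-cycles.

We ask two questions about the same coverings over a field of
characteristic~$p$. The first is how many coverings there are with given
generic simple branch points. The second is whether the equation for
$k$-cycles has a counterpart.

The description by factorisations rests on Riemann's existence theorem, which
is not available in characteristic $p$. Grothendieck~\cite{SGA1} showed that
tame coverings lift to characteristic zero, so the classical number is an
upper bound. Fulton~\cite{Ful} showed that the space of simple coverings of
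degree $n$ is \'etale over the space of branch points, and that it is finite
over this space when $p>n$. In that range the classical number is exact. When
$p\le n$, some coverings become inseparable on reduction modulo $p$ and are
lost, and the problem is to say how many remain. To our knowledge this has been
done only in special cases, which are described in Section~\ref{Searlier}.

We answer the first question for every odd $p$, every degree and every genus.
We answer the second in genus zero, which is the case of minimal
factorisations treated in~\cite{GJ00}.

\subsection{Coverings in characteristic $p$}
Throughout, $p$ is an odd prime. For a partition $\alpha\vdash n$, let
$l(\alpha)$ be its number of parts, let $\cC_\alpha$ be the corresponding
conjugacy class of $\symgp_n$, and let $Z_\alpha=n!/|\cC_\alpha|$. We call
$\alpha$ {\em tame} if none of its parts is divisible by $p$.

Let $K$ be an algebraically closed field of characteristic $p$, and let
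$v_1,\ldots,v_r$ be distinct nonzero elements of $K$. Let $\alpha,\beta\vdash n$
be tame, and let $\bfk=(k_1,\ldots,k_r)$ with $2\le k_i<p$. A {\em covering of
type $(\alpha,\beta;\bfk)$} is a finite separable map $f\colon C\to\PP^1$ of
degree $n$, from a smooth projective curve over $K$, such that
\begin{itemize}
\item the orders of the poles of $f$ form $\alpha$, and the orders of its zeros
form $\beta$;
\item over each $v_i$ there is exactly one ramified point, and its index is $k_i$;
\item there is no other ramification.
\end{itemize}
Coverings are counted up to isomorphism, with weight $1/|\Aut f|$. If $C$ is
connected and has genus $g$, then
\begin{equation}\label{eRH}
\sum_{i=1}^r(k_i-1)=2g-2+l(\alpha)+l(\beta).
\end{equation}

Let $H^{(p)}(\alpha,\beta;\bfk)$ be the number of connected coverings when
$v_1,\ldots,v_r$ are algebraically independent over $\FF_p$. It does not depend
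on $K$, by~\cite[Exp.~XIII]{SGA1}, and it is symmetric in the $k_i$. When every
$k_i$ is $2$ we denote it by $H^{(p)}_g(\alpha,\beta)$, and we denote the
corresponding complex Hurwitz number by $H_g(\alpha,\beta)$. The coverings of
Hurwitz and Fulton are those with $\alpha=\beta=[1^n]$.

\subsection{Tame ordered factorisations}
An {\em ordered factorisation of type $(\alpha,\beta)$} is a list
$(\sigma,\tau_1,\ldots,\tau_r)$ in which $\sigma\in\cC_\beta$, the $\tau_i$ are
transpositions, and $\sigma\tau_1\cdots\tau_r\in\cC_\alpha$. It is
{\em transitive} if its entries generate a transitive subgroup of $\symgp_n$.
Classically, $n!\,H_g(\alpha,\beta)$ is the number of transitive ones with
$r=2g-2+l(\alpha)+l(\beta)$.

We call the factorisation {\em tame} if each of the partial products
$$\sigma,\quad\sigma\tau_1,\quad\sigma\tau_1\tau_2,\quad\ldots,\quad
\sigma\tau_1\cdots\tau_r$$
has order prime to $p$. For example, let $p=n=3$ and let $\sigma$ be the
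identity. Then $(12)(12)(13)(13)$ is tame. The factorisation $(12)(13)(13)(12)$
is not, since its first two factors multiply to a $3$-cycle.

\subsection{The results}
The main result is the following.

\begin{theorem}\label{Tmain}
Let $\alpha,\beta\vdash n$ be tame, and let $g\ge0$. Then
$n!\,H^{(p)}_g(\alpha,\beta)$ is the number of tame transitive ordered
factorisations of type $(\alpha,\beta)$ with $2g-2+l(\alpha)+l(\beta)$
transpositions.
\end{theorem}

For longer cycles we need some coefficients. Let $\bfa=(a_1,\ldots,a_N)$, where
$2\le N\le p$, be a list of nonzero residues modulo $p$ with sum zero. For
$J\subseteq\{1,\ldots,N\}$ let $\bfa_J$ be the sublist indexed by $J$. Define
$M(\bfa)$ recursively by
\begin{equation}\label{eM}
\sum_{\cP}\frac{1}{(N-|\cP|)!}\prod_{J\in\cP}M(\bfa_J)=1,
\end{equation}
where $\cP$ runs over the set partitions of $\{1,\ldots,N\}$ such that each
$\bfa_J$, $J\in\cP$, has sum zero. Thus $M(\bfa)=(N-1)!$ if no proper nonempty
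sublist has sum zero.

Let $s_i,t_i$, for $p\nmid i$, and $u_2,\ldots,u_{p-1}$ be indeterminates, and
let $s_\alpha=s_{\alpha_1}s_{\alpha_2}\cdots$. The generating series in genus
zero is
$$\Phi=\sum H^{(p)}(\alpha,\beta;\bfk)\,s_\alpha t_\beta
\prod_{k}\frac{u_k^{r_k}}{r_k!}.$$
The sum is over tame $\alpha,\beta$ and multisets $\bfk$ that
satisfy~(\ref{eRH}) with $g=0$, and $r_k$ is the multiplicity of $k$ in $\bfk$.
Let $\Phi_j=j\,\partial\Phi/\partial s_j$.

\begin{theorem}\label{Tpde}
For $2\le k<p$,
$$\frac{\partial\Phi}{\partial u_k}=\sum_{\substack{l,m\ge1\\ l+m=k+1}}\ \sum
\frac{M(j_1,\ldots,j_m,-i_1,\ldots,-i_l)}{k\;l!\;m!}\;
s_{i_1}\cdots s_{i_l}\,\Phi_{j_1}\cdots\Phi_{j_m}.$$
The inner sum is over positive integers prime to $p$ with
$i_1+\cdots+i_l=j_1+\cdots+j_m$. These equations determine $\Phi$ from its
value $\sum_{p\nmid i}s_it_i/i$ at $u_2=\cdots=u_{p-1}=0$.
\end{theorem}

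For $k=2$ the equation reads
\begin{equation}\label{etwo}
\frac{\partial\Phi}{\partial u_2}=\frac12\sum_{p\,\nmid\, ij(i+j)}
\left(s_{i+j}\Phi_i\Phi_j+s_is_j\Phi_{i+j}\right),
\end{equation}
which is the equation of~\cite{GJ97} with the multiples of $p$ deleted. For
$k=3$, the case of the alternating group, deletion is not enough. Here
$M(\bfa)/3$ is $2$ minus the number of ways of splitting the four residues into
two pairs of sum zero. The equation for $3$-cycles in~\cite{GJ00} is recovered
when these sums are taken in the integers.

Both theorems hold for explicit branch points. Suppose that $K$ is complete for
a nontrivial non-archimedean absolute value. We call the branch points
{\em separated} if $0<|v_1|<\cdots<|v_r|$.

\begin{theorem}\label{Tsep}
Suppose that every $k_i$ is $2$, or that $g=0$. Then, for every separated choice
of branch points, the number of connected coverings of type
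$(\alpha,\beta;\bfk)$ is $H^{(p)}(\alpha,\beta;\bfk)$.
\end{theorem}

We record three consequences of Theorem~\ref{Tmain}. The first replaces
Frobenius' character formula. For irreducible characters $\chi,\psi$ of
$\symgp_n$, let $\kappa(\chi)$ be the scalar by which the sum of all
transpositions acts in $\chi$, and let
$$m(\chi,\psi)=\sum_{\gamma\vdash n,\ \gamma\ \rm tame}
\frac{\chi(\gamma)\psi(\gamma)}{Z_\gamma}.$$
This is Brauer's contribution matrix from modular representation theory. It is
the identity matrix when $p>n$.

\begin{corollary}\label{Cchar}
The number of coverings of type $(\alpha,\beta;(2,\ldots,2))$, connected or not,
with $r\ge1$ generic simple branch points is
$$\frac1{Z_\alpha Z_\beta}\sum_{\chi_1,\ldots,\chi_r}\chi_1(\beta)\,\chi_r(\alpha)
\prod_{i=1}^r\kappa(\chi_i)\prod_{i=1}^{r-1}m(\chi_i,\chi_{i+1}).$$
\end{corollary}

The second gives, in closed form, the number of coverings lost in degree $p$.

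\begin{corollary}\label{Cdegp}
Let $\alpha=\beta=[1^p]$, and let $D(x)=\prod_{|j|\le(p-1)/2}(x-jp)$. Then
$$\sum_{g\ge0}\left(H_g(\alpha,\beta)-H^{(p)}_g(\alpha,\beta)\right)x^{1-2p-2g}
=\frac{p^{2p-4}}{D(x)D'(x)}.$$
In particular, $H_0^{(p)}(\alpha,\beta)=p^{p-3}(2p-2)!/p!-p^{2p-5}$.
\end{corollary}

The third says that almost all coverings of large genus are lost.

\begin{corollary}\label{Cdecay}
Fix $n\ge p$, and let $\alpha=\beta=[1^n]$. Then
$H^{(p)}_g(\alpha,\beta)/H_g(\alpha,\beta)$ tends to zero exponentially fast as
$g\to\infty$.
\end{corollary}

Section~2 shows that a covering with separated branch points can be cut into
coverings with three branch points. These are counted in Section~3. The
results above are proved in Section~4, and Section~5 contains some checks and
the cases that we have not settled.

\subsection{Earlier work}\label{Searlier}
Osserman~\cite{Oss} studied the existence of tame coverings of genus zero whose
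branch cycles are single cycles. The closest work to ours is that of Bouw and
Osserman~\cite{BO}, who counted such coverings in degree $p$ with four branch
points. They used stable reduction of Galois coverings, and they deduced in
many cases that a suitable degeneration of the branch points keeps all
coverings separable. Proposition~\ref{Pkummer} is a statement of this kind for
any degree and any number of branch points. Some coverings with solvable
monodromy can be counted through $p$-ranks of curves, as in
Section~\ref{Scomments}.

Several of our tools are standard. Gluing tame coverings along annuli is a
familiar construction (see, for example,~\cite{ABBR}), and it gives the lower
bound in Theorem~\ref{Tmain}. In characteristic zero it leads to the tropical
count of Cavalieri, Johnson and Markwig~\cite{CJM}. The function that we
minimise is essentially the different function of Cohen, Temkin and
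Trushin~\cite{CTT}, and the identity for its slopes is their local
Riemann--Hurwitz formula. Over the complex numbers, the counts in Section~3 are
known from the work of Sugiyama~\cite{Sug}, Gendron and Tahar~\cite{GT}, and
Chen and Prado~\cite{CP}. We prove them again because we need them in
characteristic $p$. The new step is the upper bound, which comes from
Lemma~\ref{Lmin}.

\section{The degeneration of a covering}
In this section $K$ is algebraically closed and complete, of characteristic $p$,
and the branch points are separated. Curves are regarded as Berkovich analytic
spaces.

\subsection{Skeleta and differentials}
We use two standard facts. Let $C$ be a connected smooth projective curve of
genus $g$, and let $S\subset C(K)$ be a nonempty finite set with $2g-2+|S|>0$.

The first fact is the stable reduction theorem, in the form given
in~\cite{BPR}. The curve $C\setminus S$ has a {\em skeleton} $\Gamma$. This is a
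finite connected metric graph, with one infinite leg for each point of $S$. Each
open edge is the skeleton of an open annulus, and each open leg is the skeleton
of an open disc punctured at its point of $S$. The rest of $C\setminus S$ is a
disjoint union of open discs, each attached to $\Gamma$ at one point of type~2.

A point $x\in\Gamma$ of type~2 has a residue curve $C_x$, whose points are the
directions at $x$. Let $g_x$ be the genus of $C_x$, and let $\val(x)\ge1$ be the
number of these directions that lie along $\Gamma$. Then
\begin{equation}\label{estable}
2g_x-2+\val(x)\ge0,
\end{equation}
and the inequality is strict at the vertices of $\Gamma$.

The second fact is the reduction of differentials (see~\cite{TT}). A nonzero
meromorphic differential $\eta$ on $C$ has a norm $|\eta|_x$, which is continuous
on $\Gamma$. If $x$ has type~2 and $b\in K$ satisfies $|b|=|\eta|_x$, then
$\eta/b$ reduces to a nonzero meromorphic differential $\eta_x$ on $C_x$. Both
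are computed from Laurent series. Represent a direction $w$ at $x$ by an annulus
$\rho_0<|z|<1$ whose outer end is $x$, and write $\eta=\sum_jc_jz^j\,dz/z$
there. The norm of $\eta$ at radius $\rho$ is $\max_j|c_j|\rho^j$, and the
expansion of $\eta_x$ at $w$ is obtained by reducing the coefficients $c_j/b$.
This has three consequences.
\begin{enumerate}
\item[(i)] The slope of $\log|\eta|$ at $x$ in the direction $w$ is
$-1-\ord_w\eta_x$.
\item[(ii)] If $c_0=0$, then $\eta_x$ has residue zero at $w$.
\item[(iii)] If $w$ leads into an open disc on which $\eta$ is regular, then
$\ord_w\eta_x$ is the number of zeros of $\eta$ in that disc, counted with
multiplicity.
\end{enumerate}

\subsection{The minimum principle}
Let $f\colon C\to\PP^1$ be a connected covering of type $(\alpha,\beta;\bfk)$,
with $r\ge1$. Let $S$ be the set of its zeros and poles. By~(\ref{eRH}), the
skeleton $\Gamma$ exists. Let
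$$\omega=df/f.$$
This differential has simple poles at the points of $S$. Its only zeros are the
ramified points over $v_1,\ldots,v_r$, and their orders are $k_i-1$.

On the annulus belonging to an edge or a leg, $f$ has no zeros or poles.
Therefore
\begin{equation}\label{eunit}
f=c\,z^e(1+h),\qquad |h|<1,
\end{equation}
for some $c\in K^*$ and some integer $e$. We call $|e|$ the {\em weight} of the
edge or leg. The weights of the legs are the parts of $\alpha$ and $\beta$.

\begin{lemma}\label{Lmin}
Suppose that every $k_i$ is $2$, or that $C$ has genus zero. Then every edge of
$\Gamma$ has weight prime to $p$, and $|\omega|=1$ on $\Gamma$. Moreover, at each
vertex $x$ we have $|f|_x=|v_i|$ for some $i$.
\end{lemma}
\proof
From~(\ref{eunit}),
$$\omega=e\,\frac{dz}{z}+\sum_{m\ge0}(-1)^mh^m\,dh.$$
The sum has norm less than $1$. It also has residue zero. Indeed, the residue of
$h^m\,dh$ is a universal expression in the coefficients of $h$, with integer
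coefficients, and it vanishes in characteristic zero. So there are two cases. If
$p\nmid e$, then $|\omega|=1$ along the edge. If $p\mid e$, then $|\omega|<1$
along the open edge, and $c_0=0$. In the second case no slope of $\log|\omega|$
on the edge is zero.

We next locate the zeros of $\omega_x$, for a point $x\in\Gamma$ of type~2. On
each disc attached at $x$, the function $f$ has no zeros or poles, so $|f|$ is
constant there and equal to $|f|_x$. The numbers $|v_i|$ are distinct, and only
one ramified point lies over each $v_i$. Hence these discs together contain at
most one ramified point. By~(iii), we conclude the following.
\begin{quote}
$(*)$\quad Away from the directions along $\Gamma$, the differential $\omega_x$
has no pole and at most one zero. If there is such a zero, then it has order
$k_i-1$, where $|f|_x=|v_i|$.
\end{quote}

Now suppose that some edge has weight divisible by $p$. Since $|\omega|=1$ on the
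legs, $|\omega|$ attains a minimum on $\Gamma$, at a point $x$ with
$|\omega|_x<1$. By continuity, every edge through $x$ has weight divisible by
$p$. The slopes of $\log|\omega|$ leaving $x$ along $\Gamma$ are nonnegative and
nonzero, so they are at least $1$. Thus $x$ is a vertex or a point at which the
slope changes, and in either case it has type~2. By~(i) and~(ii), $\omega_x$ has
a pole of order at least $2$, with residue zero, in each of the $\val(x)$
directions along $\Gamma$.

Let $k-1$ be the order of the zero in $(*)$, with $k=1$ if there is none. The
divisor of $\omega_x$ has degree $2g_x-2$, so
\begin{equation}\label{edeg}
2g_x-2\le k-1-2\val(x).
\end{equation}
If $k\le2$, then~(\ref{edeg}) forces $g_x=0$ and $\val(x)=1$. This
contradicts~(\ref{estable}).

If $k>2$, then $C$ has genus zero. So $g_x=0$, and $\val(x)\ge2$
by~(\ref{estable}). The orders of the poles of $\omega_x$ add up to $k+1$, so
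each of them is at most $k-1<p$. Since the residues vanish, we may integrate the
partial fraction expansion. This gives $\omega_x=dF$, where $F$ is a rational
function of degree
$$k+1-\val(x)\le k-1<p.$$
The local degree of $F$ at any point is then at most $k-1$ and prime to $p$, so
every zero of $dF$ has order at most $k-2$. This contradicts the choice of $k$.

Thus all weights are prime to $p$, and $|\omega|=1$ on $\Gamma$. By~(i),
$\omega_x$ has a simple pole in each direction along $\Gamma$, so it has
$2g_x-2+\val(x)$ zeros. At a vertex this number is positive, and the last
assertion follows from~$(*)$. \qed

Let $y$ be the coordinate on $\PP^1$, and let $\gamma\vdash n$ be tame. The
{\em Kummer covering of type $\gamma$} is the disjoint union of the maps
$y=z^{\gamma_i}$. We use the same name for its restriction to an annulus or a
disc centred at $0$ or $\infty$. On each of these it has the same group of
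automorphisms, of order $Z_\gamma$.

\begin{proposition}\label{Pkummer}
Let $f$ be a covering of type $(\alpha,\beta;\bfk)$, connected or not, with
separated branch points. Suppose that every $k_i$ is $2$, or that every component
has genus zero. Then $f$ is a Kummer covering of tame type over each annulus
$|v_i|<|y|<|v_{i+1}|$, and over each of the discs $|y|<|v_1|$ and $|y|>|v_r|$.
\end{proposition}
\proof
We may treat each component separately. By~(\ref{eRH}), a component that is
unramified over all the $v_i$ has genus zero, one zero and one pole, so it is a
Kummer covering.

For any other component, apply Lemma~\ref{Lmin}. No vertex of $\Gamma$ lies over
the annulus or disc in question, and $\log|f|$ has nonzero slope on every edge.
So the preimage of the annulus is a disjoint union of annuli, each lying along an
edge or a leg. Similarly, the preimage of the disc is a disjoint union of discs
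about points of $S$. On each of these pieces~(\ref{eunit}) holds with $p\nmid e$.
Then $1+h$ has an $e$-th root, and $c^{1/e}z(1+h)^{1/e}$ is a coordinate whose
$e$-th power is $f$. \qed

\subsection{Cutting and gluing}
Let $r\ge1$. Choose $\rho>0$ with $\rho<|v_r|$, and with $\rho>|v_{r-1}|$ if
$r\ge2$. The discs
$$U_0=\{|y|<|v_r|\},\qquad U_\infty=\{|y|>\rho\}$$
cover $\PP^1$, and meet in an annulus $A$. Finite analytic coverings of $U_0$ and
$U_\infty$ can be glued along an isomorphism over $A$, and the result is
algebraic by rigid GAGA~\cite{FvdP}.

Let $f$ be as in Proposition~\ref{Pkummer}, and let $\gamma$ be its type over
$A$. Replacing $f$ over $U_\infty$ by the Kummer covering of type $\gamma$, we
obtain a covering $f'$ of type $(\gamma,\beta;(k_1,\ldots,k_{r-1}))$. Making the
same replacement over $U_0$ instead, we obtain a covering $f''$ of type
$(\alpha,\gamma;(k_r))$.

Form a bipartite graph whose vertices are the components of $f'$ and $f''$, and
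whose edges are the components of $f^{-1}(A)$. Then $f$ is connected if and only
if this graph is connected. In that case, by adding up~(\ref{eRH}) over the
vertices, we find that the genus of $f$ is the sum of the genera of the vertices
plus the first Betti number of the graph. In particular, $f'$ and $f''$ again
satisfy the hypothesis of Proposition~\ref{Pkummer}.

Conversely, let $f'$ and $f''$ be any coverings of these types that satisfy this
hypothesis. By Proposition~\ref{Pkummer}, $f'$ is a Kummer covering over
$U_\infty$, and $f''$ is a Kummer covering over $U_0$. So there are exactly
$Z_\gamma$ isomorphisms $\theta$ between them over $A$. For each $\theta$ we can
glue the part of $f'$ over $U_0$ to the part of $f''$ over $U_\infty$. The two
constructions are mutually inverse and respect isomorphisms, which proves the
following.

\begin{proposition}\label{Pglue}
Let the branch points be separated.
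\begin{enumerate}
\item If every $k_i$ is $2$, then the coverings $f$ of type $(\alpha,\beta;\bfk)$
correspond bijectively to the triples $(f',f'',\theta)$, where $\gamma$ runs over
the tame partitions of $n$.
\item For any $\bfk$, the connected coverings of genus zero correspond
bijectively to the triples in which all components have genus zero and the
bipartite graph is a tree.
\end{enumerate}
Both correspondences preserve automorphism groups.
\end{proposition}

\section{Coverings with three branch points}
We now count the coverings $f''$. Consider a connected covering of genus zero
with $r=1$ and $k_1=k$. By~(\ref{eRH}) it has $N=k+1\le p$ zeros and poles. Label
them $x_1,\ldots,x_N$, and place the ramified point over $v_1$ at $z=\infty$.
Then
$$f=v_1\prod_{i=1}^N(z-x_i)^{a_i},$$
where the $a_i$ are the orders of the zeros and the negatives of the orders of
the poles. The ramification index at $\infty$ is $k$ if and only if $df/f$ is a
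nonzero multiple of $dz/\prod_i(z-x_i)$. By rescaling $z$ we can make this
multiple equal to $1$, so that
\begin{equation}\label{eres}
\sum_{i=1}^N\frac{a_i}{z-x_i}=\frac1{\prod_{i=1}^N(z-x_i)}.
\end{equation}
The rescaling is unique up to a $k$-th root of unity. So the number of labelled
coverings is $1/k$ times the number of solutions of~(\ref{eres}), in distinct
points $x_i$, up to translation. A labelled covering has no nontrivial
automorphism, since $N\ge3$.

We count these solutions by perturbing the $a_i$. Some of the points may then
come together, so we first allow multiple poles. Let $n_1+\cdots+n_s=N\le p$,
where $s\ge2$ and $n_j\ge1$. For distinct points $y_1=0,y_2,\ldots,y_s$, let
$$P=\prod_{j=1}^s(z-y_j)^{n_j},\qquad R_j(y)=\Res_{y_j}\frac{dz}{P}.$$

\begin{lemma}\label{Lgeneric}
Over an algebraically closed field of characteristic $p$, the following hold.
\begin{enumerate}
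\item The residues $R_j(y)$ are not all zero.
\item Let $\epsilon$ be generic subject to $\sum_j\epsilon_j=0$. Then the system
$R_j(y)=\epsilon_j$ has exactly $(N-1)!/(N-s)!$ solutions, all of them simple.
\item If every $n_j$ is $1$, then every solution is simple, for any $\epsilon$.
\end{enumerate}
\end{lemma}
\proof
Let $Q=\prod_j(z-y_j)^{n_j-1}$. For $0\le d\le s-2$, let $G_d$ be the primitive
of $z^dQ$ of degree $N-s+d+1$ with $G_d(0)=0$. It exists because this degree is
less than $p$. Put
$$I_d(y,\epsilon)=\sum_{j=1}^s\epsilon_jG_d(y_j),$$
a homogeneous polynomial in $y$ of degree $N-s+d+1$. Since $G_d-G_d(y_j)$
vanishes to order at least $n_j$ at $y_j$, the sum of the finite residues of
$G_d\,dz/P$ is $I_d(y,R(y))$. By the residue theorem, $\epsilon=R(y)$ therefore
satisfies
\begin{equation}\label{emom}
I_0=\cdots=I_{s-3}=0,\qquad I_{s-2}=\frac1{N-1}.
\end{equation}
This proves part~1.

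Now allow the $y_j$ to coincide, and suppose that they take $s'\ge2$ distinct
values. Let $G$ be a linear combination of $G_0,\ldots,G_{s'-2}$ that takes the
same value $c$ at all of these. Then $G-c$ has at least $N-s+s'$ roots, counted
with multiplicity, which exceeds its degree. So the combination is trivial.
It follows that $G_0,\ldots,G_{s'-2}$, together with the constant $1$, span all
functions on the $s'$ values. Hence, if $\sum_j\epsilon_j=0$ and
$I_0=\cdots=I_{s'-2}=0$, then the $\epsilon_j$ sum to zero over each group of
equal $y_j$.

Taking $s'=s$ shows that, for distinct $y_j$, the system~(\ref{emom}) is
equivalent to $R(y)=\epsilon$. For generic $\epsilon$, no proper subsum vanishes.
So every solution of~(\ref{emom}) has distinct coordinates, and the homogeneous
system $I_0=\cdots=I_{s-2}=0$ has only the solution $y=0$. By B\'ezout's theorem
the map $R$ has degree
$$\prod_{d=0}^{s-2}(N-s+d+1)=\frac{(N-1)!}{(N-s)!}.$$
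This is prime to $p$, so $R$ is separable, and part~2 follows.

Finally, let every $n_j$ be $1$. Then the $\epsilon_j=R_j(y)$ are nonzero, and the
Jacobian matrix of~(\ref{emom}) has entries $\epsilon_jy_j^{\,d}$, for
$2\le j\le s$ and $0\le d\le s-2$. It is a nonsingular Vandermonde matrix, which
proves part~3. \qed

\begin{proposition}\label{Pthree}
Let $2\le N\le p$, and let $a_1,\ldots,a_N$ be nonzero residues modulo $p$ with
sum zero. Then~(\ref{eres}) has exactly $M(\bfa)$ solutions in distinct points,
up to translation.
\end{proposition}
\proof
Let $M'(\bfa)$ be the number of solutions. We show that $M'$
satisfies~(\ref{eM}). Let $\epsilon$ be generic with sum zero, and work in the
completed algebraic closure of $\FF_p(\epsilon)((\varpi))$. Replace each $a_i$ by
$a_i'=a_i+\varpi\epsilon_i$. By Lemma~\ref{Lgeneric}(2), there are then exactly
$(N-1)!$ solutions. We classify them by the way in which the $x_i$ cluster.

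Let $\eta=dz/\prod_i(z-x_i)$. Consider a closed disc that contains at least two of
the $x_i$, and is the smallest disc containing these. Its residue classes divide
them into at least two {\em clusters} $J$. The reduction of $\eta$ at this disc is
a multiple of a differential $dz/P$, which has a nonzero residue by
Lemma~\ref{Lgeneric}(1). So the norm of $\eta$ at the disc is the largest of the
numbers $|\sum_{i\in J}a'_i|$. Each of these is $|\varpi|$ if $\bfa_J$ has sum
zero, and is $1$ otherwise. Moreover, the norm of $\eta$ increases strictly when
we pass to the smallest disc containing a cluster with at least two points.

Apply this to the smallest disc containing all the $x_i$. If the norm there is
$1$, then every cluster is a single point, and the solution reduces to a solution
of~(\ref{eres}). By Lemma~\ref{Lgeneric}(3) and Hensel's lemma, there are
$M'(\bfa)$ solutions of this kind.

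Otherwise the norm is $|\varpi|$. The clusters then form a partition $\cP$ into
$s\ge2$ blocks with sum zero. The norm is $1$ at the smallest disc containing any
one block, and the clusters of that disc are single points. To count these
solutions, fix $\cP$, and choose $\lambda$ and $\lambda_J$, for $J\in\cP$, with
$$\lambda^{1-N}=\varpi,\qquad\lambda_J^{1-|J|}\lambda^{|J|-N}=1.$$
Then $|\lambda_J|<|\lambda|$. Write $x_i=\lambda y_J+\lambda_J\xi_i$ for $i\in J$,
where $y_J=0$ for one block and $\xi_i=0$ for one index in each block. The
solutions belonging to $\cP$ are those for which the $y_J$ are integral with
distinct reductions, and the same holds for the $\xi_i$ within each block.

The equations to be solved are $\Res_{x_i}\eta=a_i'$. In each block, replace one
of them by their sum over the block, divided by $\varpi$. The new equations have
integral coefficients in the region just described, and they reduce to
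$$R_J(y)=\sum_{i\in J}\epsilon_i,\qquad
\Res_{\xi_i}\frac{d\xi}{\prod_{i'\in J}(\xi-\xi_{i'})}
=a_i\prod_{J'\ne J}(y_J-y_{J'})^{|J'|}\quad(i\in J),$$
where $R$ is formed with the multiplicities $|J|$. One of the equations for the
$R_J$ is redundant, both before and after reduction, and we omit it. The reduced
system is block triangular. By Lemma~\ref{Lgeneric}(2), its first part has
$(N-1)!/(N-s)!$ simple solutions $y$. For each of these, the equations for the
block $J$ become~(\ref{eres}) for $\bfa_J$ after $\xi$ is rescaled, so they have
$M'(\bfa_J)$ simple solutions. By Hensel's lemma, each solution of the reduced
system lifts uniquely.

Adding the contributions gives
$$(N-1)!=\sum_{\cP}\frac{(N-1)!}{(N-|\cP|)!}\prod_{J\in\cP}M'(\bfa_J),$$
which is~(\ref{eM}). \qed

\section{Proofs of the theorems}
We may choose branch points that are both separated and algebraically
independent. For example, take $v_i=b_i\varpi^{-i}$ in the completed algebraic
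closure of $\FF_p(b_1,\ldots,b_r)((\varpi))$. So, if a count takes the same value
for all separated branch points, then that value is the generic one.
Theorem~\ref{Tsep} will follow from this remark in the course of the next two
proofs.

\subsection{Proof of Theorem~\ref{Tmain}}
For separated branch points, let $B_r(\alpha,\beta)$ be the number of coverings,
connected or not, with $r$ simple branch points. When $r=0$ the only coverings
are the Kummer coverings. So $B_0(\alpha,\beta)$ is $1/Z_\alpha$ if
$\alpha=\beta$, and is zero otherwise.

Let $r=1$. By~(\ref{eRH}), one component has genus zero and three zeros and poles
in all, and the others are Kummer coverings. When the three orders are prime to
$p$, there is exactly one labelled component of the first kind, since
$M(\bfa)=2$ for $N=3$. The same description holds over the complex numbers. So,
for tame $\alpha$ and $\gamma$, the number $B_1(\alpha,\gamma)$ has its classical
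value. That is, $Z_\gamma B_1(\alpha,\gamma)$ is the number of transpositions
$\tau$ with $\sigma\tau\in\cC_\alpha$, for any fixed $\sigma\in\cC_\gamma$.

By Proposition~\ref{Pglue}(1),
\begin{equation}\label{erec}
B_r(\alpha,\beta)=\sum_{\gamma\ \rm tame}
Z_\gamma\,B_1(\alpha,\gamma)\,B_{r-1}(\gamma,\beta).
\end{equation}
It follows by induction on $r$ that $n!\,B_r(\alpha,\beta)$ is the number of tame
ordered factorisations of type $(\alpha,\beta)$ with $r$ transpositions,
transitive or not.

It remains to pass to connected coverings. A covering splits into its components,
and any subset of a separated set of branch points is separated. A factorisation
splits in the same way over the orbits of the group that it generates, and it is
tame if and only if its restriction to each orbit is tame. So the two
disconnected counts are given by the same expression in the connected counts.
Induction on $n$ shows that the connected counts agree.

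This holds for every separated choice of branch points. It therefore proves
Theorem~\ref{Tmain}, and also Theorem~\ref{Tsep} when every $k_i$ is $2$. \qed

\subsection{Proof of Theorems~\ref{Tpde} and~\ref{Tsep}}
We use induction on $r$. For $r=0$, the connected coverings are the maps $y=z^i$
with $p\nmid i$. Each has $i$ automorphisms, which gives the initial value of
$\Phi$.

Now let $r\ge1$, let the branch points be separated, and let $k_r=k$. We count
the triples in Proposition~\ref{Pglue}(2). The covering $f''$ has one component
$X$ that is ramified over $v_r$. Its other components are Kummer coverings, and
each of them only continues a pole of $f'$, without changing its order or the
weight of the covering.

Suppose that $X$ has poles of orders $i_1,\ldots,i_l$ and zeros of orders
$j_1,\ldots,j_m$, so that $l+m=k+1$. We label these, and divide by $l!\,m!$. By
Proposition~\ref{Pthree} and the discussion of~(\ref{eres}), there are
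$$\frac1k\,M(j_1,\ldots,j_m,-i_1,\ldots,-i_l)$$
choices for $X$. The poles of $X$ are poles of $f$, and contribute
$s_{i_1}\cdots s_{i_l}$.

The bipartite graph is a tree precisely when $f'$ has $m$ components, one attached
at each zero of $X$. At a zero of order $j$ we choose a connected covering of
genus zero, a pole of order $j$ on it, and one of the $j$ ways of gluing. The
branch points $v_1,\ldots,v_{r-1}$ are distributed among the $m$ components in all
possible ways. Each component has separated branch points, so by induction the
components are counted by the coefficients of $\Phi$. These choices therefore
contribute $\Phi_{j_1}\cdots\Phi_{j_m}$.

Thus the number of coverings $f$ is given by the appropriate coefficient on the
right hand side of the equation in Theorem~\ref{Tpde}. It does not depend on the
separated branch points, so it is $H^{(p)}(\alpha,\beta;\bfk)$. This completes the
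induction, and proves both theorems. \qed

\subsection{Proofs of the corollaries}
For Corollary~\ref{Cchar}, substitute Frobenius' formula
$$B_1(\alpha,\gamma)=\frac1{Z_\alpha Z_\gamma}
\sum_\chi\kappa(\chi)\chi(\alpha)\chi(\gamma)$$
into~(\ref{erec}). The sum over each intermediate partition $\gamma$ produces one
factor $m(\chi_i,\chi_{i+1})$. \qed

For Corollary~\ref{Cdegp}, regard a factorisation as a walk in $\symgp_p$ whose
steps are transpositions. A walk fails to be tame exactly when it visits a
$p$-cycle, and it is then transitive. Give a walk with $r$ steps the weight
$x^{-r-1}$. Let $W_1$ be the series for walks from a fixed $p$-cycle to the
identity, and let $W_2$ be the series for walks from a fixed $p$-cycle to any
$p$-cycle.

Only the hook characters $\chi_j$, for $0\le j<p$, are nonzero on a $p$-cycle.
They take the value $(-1)^j$ there, they have degree $\binom{p-1}{j}$, and
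$\kappa(\chi_j)=p(p-1-2j)/2$. Hence
$$W_1=\frac1{p!}\sum_j\frac{(-1)^j\binom{p-1}{j}}{x-\kappa(\chi_j)}
=\frac{p^{p-2}}{D(x)},\qquad
W_2=\frac1p\sum_j\frac1{x-\kappa(\chi_j)}=\frac{D'(x)}{p\,D(x)}.$$
The series for walks from the identity to any $p$-cycle is $(p-1)!\,W_1$. Cut
these walks, and also the closed walks at the identity that are not tame, at
their first visit to a $p$-cycle. Comparing the two decompositions shows that the
series for the closed walks that are not tame is $(p-1)!\,W_1^2/W_2$. Division by
$p!$ gives the stated identity. The value for $g=0$ follows from its leading term
and Hurwitz's formula $H_0([1^n],[1^n])=n^{n-3}(2n-2)!/n!$. \qed

For Corollary~\ref{Cdecay}, note that tame factorisations are closed walks in a
proper induced subgraph of the Cayley graph of $\symgp_n$ with respect to the
transpositions. That Cayley graph is connected and regular of degree $\binom n2$.
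By the Perron--Frobenius theorem, the subgraph has spectral radius
$\Lambda<\binom n2$, so $H_g^{(p)}\le\Lambda^r/n!$, where $r=2g+2n-2$. On the
other hand, $H_g\sim2\binom n2^r/n!^2$ by Frobenius' formula, since the
intransitive walks form an exponentially small proportion of the total. \qed

\section{Computational comments and open cases}\label{Scomments}
For $\alpha=\beta=[1^n]$ and $g=0$, the classical numbers in degrees $3$, $4$ and
$5$ are $4$, $120$ and $8400$. Theorem~\ref{Tmain} gives $1$ and $12$ for the
first two when $p=3$, and it gives $5275$ for the third when $p=5$. We have
compared the theorems with three independent calculations.

First, let $n=p=3$. A factorisation of the identity is tame when
$\tau_{2i-1}=\tau_{2i}$ for all $i$, so
$H_g^{(3)}([1^3],[1^3])=(3^{g+1}-1)/2$. These coverings correspond to the
unramified cyclic triple coverings of a generic hyperelliptic curve of genus
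$g+1$. The count therefore says that this curve is ordinary, in agreement with
Glass and Pries~\cite{GP}.

Second, consider polynomials, for which $\alpha=[n]$ and $\beta=[1^n]$. Let
$w_n=n\,H_0^{(p)}([n],[1^n])/(n-1)!$ for $p\nmid n$, and let $w_n=0$ otherwise.
Then $w_1=1$, and~(\ref{etwo}) gives
$$(n-1)\,w_n=\frac n2\sum_{i+j=n}w_iw_j\qquad(p\nmid n).$$
Without the restriction on $n$, this is the recurrence for the coefficients of
the solution of $w=xe^w$, the series that is central to~\cite{GJ00}. For $p=3$ it
gives $4$ quintics with prescribed critical values, in place of $25$.

This number can be found directly. The critical points $z_1,\ldots,z_4$ of
$z^5+az^3+bz^2+cz+d$ lie on the conic $\sum z_i=\sum z_i^2=0$, and the critical
values are $v_i=az_i^3-cz_i+d$, where $d=\sum v_i$. So the point $(v_i-d)$ of the
plane $\sum z_i=0$ lies on the line through $(z_i)$ and $(z_i^3)$. This condition
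has degree $8$ on the conic. Removing the four points defined over $\FF_3$, where
the line is undefined, leaves $4$ solutions.

Third, let $n=p=5$, with a $3$-cycle over each of four branch points.
Theorem~\ref{Tpde} gives $4$ coverings, in place of the classical $9$, in
agreement with~\cite{BO}.

The separation of the branch points in Theorem~\ref{Tsep} cannot be omitted. For
$p=3$ and $\alpha=\beta=[2,1]$ we have $H_0^{(3)}(\alpha,\beta)=1$. But there is no
such covering when $v_2=-v_1$, because the elliptic curve branched over $0$,
$\infty$ and $\pm v_1$ is supersingular.

Three problems remain open. We have not treated cycles of length $k\ge3$ in
positive genus. There,~(\ref{edeg}) allows a minimum at a point with $g_x>0$, and
we do not know how many coverings degenerate in this way. We have also not
allowed several ramified points over one $v_i$, since $(*)$ can then fail.
Finally, we do not know whether~(\ref{etwo}) has a solution in closed form
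comparable to Hurwitz's formula.

\end{document}
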